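\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1}}

\title{Preserving Minimum Cuts in Directed Graphs via Correlated Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a directed analogue of Karger's sampling theorem for the minimum cut. The edges of any $n$-vertex directed graph with minimum cut $\lambda$ can be partitioned, in randomized polynomial time, into $t$ spanning subgraphs that each have minimum cut at least $(1-\eps)\lambda/t$, provided $\lambda/t\ge C\log n/\eps^3$. The graph need not be Eulerian or balanced in any sense. Independent sampling can disconnect such a graph even when $\lambda$ is nearly $n$.

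For $\lambda=\omega(\log n)$, it follows that the graph contains $(1-o(1))\lambda$ edge-disjoint spanning arborescences with arbitrarily prescribed roots and directions, which is asymptotically optimal. It also contains $(1/2-o(1))\lambda$ edge-disjoint strongly connected spanning subgraphs.

The proof has two steps. First, we refine Mader's splitting-off construction to cut the edge set into trails. Second, we color the trails independently and show that $n-1$ auxiliary Eulerian graphs control all the directed cuts.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{mincut} of a directed graph (or \emph{digraph}) $G=(V,E)$ is the least number of edges leaving a nonempty proper subset of $V$. We call $G$ \emph{$\lambda$-edge-connected} if its mincut is at least $\lambda$.\footnote{Parallel edges are allowed, and an edge of integer weight $w$ is treated as $w$ parallel edges. Running times are polynomial in the resulting number of edges. Throughout, $n=|V|\ge2$.} In undirected graphs, a basic tool for this quantity is Karger's sampling theorem~\cite{Kar99}. If each edge is assigned to one of $t$ parts at random and $\lambda/t\ge C\log n/\eps^2$, then with high probability every part has mincut at least $(1-\eps)\lambda/t$. A single part is a \emph{skeleton} of the graph, with a mincut of logarithmic value.

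This fails badly in digraphs. Join $x$ to $y$ by $\lambda$ internally disjoint paths of length $\lceil 2\log_2\lambda\rceil$. For every inner vertex $v$ of these paths, add $\lambda$ copies each of $(y,v)$ and $(v,x)$. The result is $\lambda$-edge-connected and has $O(\lambda\log\lambda)$ vertices. Yet a random half of its edges contains no $x$--$y$ path, except with probability at most $1/\lambda$. The cause is that a digraph can have exponentially many minimum cuts. Cen, Li, Nanongkai, Panigrahi, Quanrud and Saranurak~\cite{CLN+21} worked around this with \emph{partial} sparsification, which protects only cuts with at most $k$ vertices on the sink side and reduces the mincut to about $k\log n$.

In the example, one should sample whole paths instead of single edges. We show that every digraph has such a set of units to sample.

\subsection{Our Results}

Our main result is that directed edge connectivity can be divided with only a lower-order loss.

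\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds for every $\lambda$-edge-connected digraph $G$ on $n$ vertices.
\begin{enumerate}[label=(\alph*)]
\item If $a,b\ge0$ are integers with $a+b\le\lambda-C\lambda^{2/3}\log^{1/3}n$, then $E$ can be partitioned into an $a$-edge-connected and a $b$-edge-connected spanning subgraph.
\item For every integer $t\ge1$, $E$ can be partitioned into $t$ spanning subgraphs, each with mincut at least $\lambda/t-C(\lambda/t)^{2/3}\log^{1/3}n$.
\end{enumerate}
Both partitions can be found in expected polynomial time.
\end{theorem}

The leading terms are optimal, since the parts must share the edges of a minimum cut. Part (b) becomes nontrivial at $\lambda/t=\Theta(\log n)$, the same threshold as in Karger's theorem. It gives a directed skeleton with no restriction on the sizes of the two sides of a cut.

\begin{theorem}\label{thm:skeleton}
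There is a constant $C$ such that the following holds. Let $G$ have mincut $\lambda$, let $\eps\in(0,1/2)$, and let $t\ge1$ be an integer with $\lambda/t\ge C\log n/\eps^3$. In expected polynomial time one can sample a spanning subgraph $H$ with $O(n\lambda/t)$ edges such that:
\begin{enumerate}[label=(\roman*)]
\item each edge of $G$ belongs to $H$ with probability at most $1/t$;
\item the mincut of $H$ is always at least $(1-\eps)\lambda/t$;
\item each fixed minimum cut of $G$ has value at most $(1+\eps)\lambda/t$ in $H$ with probability at least $1/2$.
\end{enumerate}
\end{theorem}

We next turn to packing. An \emph{out-arborescence} (\emph{in-arborescence}) is a spanning tree directed away from (toward) its root. Edmonds~\cite{Edm73} showed that a $\lambda$-edge-connected digraph has $\lambda$ edge-disjoint arborescences of either one direction. We show that the two directions can be mixed at almost no cost.

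\begin{theorem}\label{thm:packing}
Every $\lambda$-edge-connected digraph on $n$ vertices contains $\lambda-O(\lambda^{2/3}\log^{1/3}n)$ edge-disjoint arborescences, where the root and direction of each may be prescribed arbitrarily. It also contains $\lambda/2-O(\lambda^{2/3}\log^{1/3}n)$ edge-disjoint strongly connected spanning subgraphs.
\end{theorem}

A directed cycle on $n>\lambda+1$ vertices, with $\lambda$ copies of each edge, has too few edges for $\lambda+1$ arborescences. So the first bound is asymptotically optimal. The second has the same leading term as the Nash-Williams--Tutte bound for spanning trees of undirected graphs~\cite{NW61,Tut61}.

Finally, a \emph{dicut} is a cut all of whose edges point the same way, and a \emph{dijoin} is an edge set that meets every dicut.

\begin{theorem}\label{thm:dijoin}
Let an $n$-vertex digraph have nonnegative integer edge weights $w$ under which every dicut has weight at least $\tau$. Then it has $\tau/2-O(\tau^{2/3}\log^{1/3}n)$ dijoins that use each edge $e$ at most $w(e)$ times in total.
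\end{theorem}

\smallskip\noindent{\em Remark:}
These bounds say nothing when the connectivity is below a constant times $\log n$, and we do not know whether the exponent $2/3$ can be lowered to Karger's $1/2$. The skeleton preserves the mincut, not all cuts: a large cut of $G$ may become a small cut of $H$. We also do not obtain a faster mincut algorithm.

\paragraph{Related Work.}
Sparsifiers that preserve all cuts do not exist for general digraphs. They do exist for \emph{balanced} digraphs, in which the two directions of each cut have comparable weight~\cite{IT18,CCPS21}. For cuts directed away from a fixed root, a skeleton follows from Edmonds' theorem. Applying that theorem in both directions and taking the union can double the probability of an edge, and it does not give a partition.

On the algorithmic side, almost-linear time is now known for approximate directed mincut~\cite{Qua25,Mos25} and for exact directed mincut~\cite{FLSW26}. The exact algorithm samples one rooted arborescence at a time and does not split the graph.

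Thomassen~\cite{Tho89} conjectured that large enough edge connectivity forces an in-arborescence disjoint from an out-arborescence. Bang-Jensen and Yeo~\cite{BY04} conjectured that it forces two disjoint strongly connected spanning subgraphs. Both conjectures ask for an absolute constant, and the published results that we know of treat special classes of digraphs; see~\cite{BBHY22}. Theorem~\ref{thm:packing} addresses the quantitative form of these questions when $\lambda=\omega(\log n)$.

For dijoins, Cornu\'ejols, Liu and Ravi~\cite{CLR23} obtained a packing of size $\lfloor\tau/6\rfloor$ in unweighted digraphs. Shepherd and Vetta~\cite{SV05} obtained a half-integral packing of value $\tau/2$ in weighted digraphs and conjectured that an integral packing of size $\Omega(\tau)$ exists. Theorem~\ref{thm:dijoin} gives $(1/2-o(1))\tau$ when $\tau=\omega(\log n)$.

\subsection{Our Techniques}

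It suffices to color the edges red and blue so that each color keeps about half of the connectivity. We start from Mader's theorems~\cite{Mad74,Mad82}, which take a $\lambda$-edge-connected digraph apart one vertex at a time. Each round discards redundant edges and then pairs the $\lambda$ edges entering some vertex with the $\lambda$ edges leaving it. Following the pairings partitions $E$ into trails. If every vertex has about $\lambda/2$ of its pairs on trails of each color, then both colors are well connected.

Coloring these trails at random does not work, because one trail may contain all the pairs of a vertex. Cutting the trails at every vertex does not work either, since that is independent sampling.

\paragraph{Hubs.}
We therefore postpone the pairing. An eliminated vertex remains a \emph{hub}, at which trails are cut, as long as the part of the graph still being processed visits it at least $\mu$ times. Only then is it \emph{dissolved}, and only its last few visits are glued. Each vertex gives up fewer than $\mu$ units of connectivity in this process.

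\paragraph{Random shortcuts.}
The last visits of a hub could still end up on one trail and so receive one color. To prevent this, whenever we glue two trails that share a vertex, we toss a coin to decide whether to detach the resulting closed trail. Keeping it benefits the vertex being dissolved, and detaching it benefits the vertices dissolved earlier. A fair coin leaves every vertex attached by $\Omega(\mu)$ independently colored connections.

\paragraph{Counting cuts.}
Just after any elimination, the edges still being processed form an Eulerian graph on the hubs and a contracted root. The connections above make this graph well connected, which bounds the number of cuts that could become too small. This plays the role of the star overlay of~\cite{CLN+21}, but uses edges of $G$ itself. The counting is done with a tree packing, as in Karger~\cite{Kar00}.

\paragraph{Summary.}
We lose $\mu$ in building the trails and $O(\lambda\sqrt{\log n/\mu})$ in coloring them. The two losses are equal at $\mu=\Theta(\lambda^{2/3}\log^{1/3}n)$.

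\section{Halving a Directed Graph}\label{sec:halve}

This section proves the following statement, from which all our results are derived in Section~\ref{sec:apps}.

\begin{theorem}\label{thm:halve}
There is a constant $C_2$ and a randomized polynomial-time algorithm that colors the edges of a $\lambda$-edge-connected digraph red and blue so that, with probability at least $1-1/n$, each color has mincut at least $\lambda/2-C_2\lambda^{2/3}\ln^{1/3}n$.
\end{theorem}

A \emph{trail} is a directed walk that repeats no edge. It may visit a vertex many times. The auxiliary objects in the proof are families of walks, where a walk on a set $U$ is simply a sequence of elements of $U$.

\begin{definition}
Let $\cW$ be a family of walks on $U$. A \emph{step} is a pair of consecutive entries of a walk. For $Z\subseteq U$, let $N(Z)$ be the number of walks that start in $Z$ and end outside $Z$. The family is \emph{balanced} if every element starts as many walks as it ends. It is \emph{$h$-connected} if, for every nonempty $Z\subsetneq U$, at least $h$ walks visit both $Z$ and $U\setminus Z$.
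\end{definition}

In a balanced family, $N(Z)=N(U\setminus Z)$. Let $C_0$ be a sufficiently large constant. The first lemma produces the units that we color.

\begin{lemma}\label{lem:decomp}
Let $G$ be $\lambda$-edge-connected and let $h$ be an integer with $C_0\ln n\le h\le\lambda/54$. A randomized polynomial-time algorithm computes
\begin{itemize}[noitemsep]
\item an ordering $v_1,\dots,v_n$ of $V$ and a partition $\cP$ of $E$ into trails, called \emph{pieces};
\item for each $i<n$, a subfamily $\cP_i\subseteq\cP$ and a set $A_i\supseteq\{v_i,\dots,v_n\}$ that contains both ends of every piece of $\cP_i$.
\end{itemize}
Form $\cW_i$ from $\cP_i$ by deleting all visits to vertices outside $A_i$ and renaming each of $v_{i+1},\dots,v_n$ as $\rho$. This is a family of walks on $U_i=(A_i\cap\{v_1,\dots,v_i\})\cup\{\rho\}$. With probability at least $1-n^{-10}$, for all $i<n$:
\begin{enumerate}[label=(\roman*),noitemsep]
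\item $\cW_i$ is balanced;
\item $N(Z)\ge\lambda-54h$ for every $Z\subseteq U_i\setminus\{\rho\}$ that contains $v_i$;
\item $\cW_i$ is $h$-connected.
\end{enumerate}
\end{lemma}

The second lemma says that such families can be colored at random.

\begin{lemma}\label{lem:sample}
Let $\eps\in(0,1/2]$, let $h\ge C_0\ln n/\eps^2$ be an integer, and let $k\ge h/\eps$. Let $\cW$ be a balanced, $h$-connected family of walks on a set of at most $n$ elements. Color each walk red independently with probability $1/2$. With probability at least $1-n^{-10}$, every set $Z$ with $N(Z)\ge k$ is left by at least $(1-\eps)k/2$ steps of red walks.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:halve}]
Set $\eps=(108C_0\ln n/\lambda)^{1/3}$. We show that each color has mincut at least $\lambda/2-\eps\lambda$, which is trivial if $\eps>1/2$. Otherwise, let $h=\lceil C_0\ln n/\eps^2\rceil$ and $k=\lambda-54h$. Then $54h\le\eps\lambda$, so $k\ge(1-\eps)\lambda\ge h/\eps$.

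Apply Lemma~\ref{lem:decomp} and color each piece red or blue, uniformly and independently. Apply Lemma~\ref{lem:sample} to each $\cW_i$ and to its reversal, once for each color. By balance, reversal does not change $N(Z)$. All these applications succeed together with probability at least $1-1/n$.

Let $Y$ be a nonempty subset of $V\setminus\{v_n\}$, and let $v_i$ be its vertex of largest index. The set $Z=Y\cap A_i$ satisfies $N(Z)\ge k$ in $\cW_i$. So each color has at least $(1-\eps)k/2\ge\lambda/2-\eps\lambda$ steps leaving $Z$, and at least as many entering $Z$.

A step leaving $Z$ corresponds to a subtrail of a piece from $Y$ to $V\setminus Y$, which contains an edge leaving $Y$. Different steps correspond to edge-disjoint subtrails. The same holds for entering steps. Every cut of $G$ has a side that avoids $v_n$, so the theorem follows.
\end{proof}

\paragraph{Organization of the rest of this section.}
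Section~\ref{sec:build} constructs the pieces. Section~\ref{sec:tracks} proves properties (i) and (ii) of Lemma~\ref{lem:decomp}, and Section~\ref{sec:anchors} proves property (iii). Section~\ref{sec:sample} proves Lemma~\ref{lem:sample}.

\subsection{Constructing the Pieces}\label{sec:build}

We use two theorems of Mader, both valid with parallel edges; see also~\cite{Fra11}. \emph{Splitting off} the edges $(u,v)$ and $(v,u')$ means replacing them by the edge $(u,u')$, which may be a loop.

\begin{theorem}[\cite{Mad74,Mad82}]\label{thm:mader}
\leavevmode
\begin{enumerate}[label=(\alph*),noitemsep]
\item If a $\lambda$-edge-connected digraph has at least two vertices and no edge can be deleted without destroying $\lambda$-edge-connectivity, then some vertex has in-degree and out-degree exactly $\lambda$.
\item Let $v$ be a vertex of a digraph with equal in-degree and out-degree. Suppose there are $\lambda$ edge-disjoint $u$--$u'$ paths for all distinct $u,u'\ne v$. Then the edges entering $v$ can be paired with those leaving $v$ so that splitting off all pairs and deleting $v$ gives a $\lambda$-edge-connected digraph.
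\end{enumerate}
\end{theorem}

The pairing in (b) can be found one pair at a time, testing each choice with maxflow computations.

\paragraph{The state.}
Let $\mu=54h\le\lambda$. Each vertex is first \emph{active}, then a \emph{hub}, and finally \emph{dissolved}, except for one vertex that stays active. Number the vertices $v_1,\dots,v_n$ in the order in which they stop being active, with $v_n$ the one that never does. We call $v_j$ \emph{higher} than $v_i$ if $j>i$.

Each edge is \emph{live} or \emph{retired}. The live edges are partitioned into trails called \emph{routes}. Both ends of a route are active, and none of its inner vertices is. Replacing every route by one edge between its ends gives a digraph $D$ on the active vertices, which will always be $\lambda$-edge-connected.

Some inner visits of the routes are marked as \emph{breakpoints}. Outside a call to \textsc{Dissolve} (defined below), these are exactly the visits to hubs. Cutting the routes at their breakpoints gives the \emph{live pieces}. A hub is \emph{light} if it has fewer than $\mu$ breakpoints on routes.

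\begin{algorithm}[t]
\caption{Constructing the pieces.}\label{alg:pieces}
Make every vertex active and every edge a route of its own.\\
\For{$i=1$ \KwTo $n$}{
\textsc{Prune:} retire routes one at a time, as long as $D$ remains $\lambda$-edge-connected. If $i=n$, retire all routes.\\
\While{some hub is light}{call \textsc{Dissolve}$(w)$ for the lowest light hub $w$.}
\If{$i<n$}{
\textsc{Eliminate:} choose a vertex $v_i$ of $D$ and a pairing at it by Theorem~\ref{thm:mader}.\\
Concatenate each pair of routes, mark the $\lambda$ junctions as breakpoints, and make $v_i$ a hub.}
}
\end{algorithm}

The construction is Algorithm~\ref{alg:pieces}. A \emph{stage} is one execution of \textsc{Prune}, \textsc{Dissolve} or \textsc{Eliminate}. The algorithm maintains the following invariant.
\begin{equation}\label{inv}
\parbox{0.85\linewidth}{Between any two breakpoints of the same vertex on a route, there is a breakpoint of a higher vertex.}
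\end{equation}

\paragraph{Dissolving a hub.}
\textsc{Dissolve}$(w)$ handles the breakpoints of $w$ one at a time and then declares $w$ dissolved. Let $\beta$ be the current breakpoint. Call a vertex $y$ a \emph{candidate} if the route of $\beta$ has two breakpoints of $y$ such that $\beta$ lies between them, and every other breakpoint between them belongs to a vertex lower than $y$. By \eqref{inv}, a candidate is lower than $w$.

\begin{itemize}
\item \emph{Excision.} If there is a candidate, let $y$ be the highest one. Remove from the route the closed trail between the two breakpoints of $y$, and retire it. The shortened route and the closed trail each keep one breakpoint of $y$ at the place of the cut. We say the excision is \emph{at $y$}.

\item \emph{Gluing.} Otherwise, let $P$ and $Q$ be the live pieces ending and starting at $\beta$. Unmark $\beta$, so that $PQ$ becomes one live piece, and toss a fair coin. If it shows heads and $P,Q$ have a common inner vertex, take a \emph{shortcut}, as follows. Let $x$ be the first inner vertex of $P$ that is also an inner vertex of $Q$. Remove and retire the closed trail from the first inner visit to $x$ in $P$ to the last inner visit to $x$ in $Q$. It contains no breakpoint, and we regard it as starting and ending at $w$.
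\end{itemize}

The closed trail of a shortcut visits every common inner vertex of $P$ and $Q$. Neither operation changes the ends of a route, so \textsc{Dissolve} does not change $D$.

\paragraph{The output.}
Cut each pruned route and each excised trail at its breakpoints. The resulting trails, together with the closed trails of the shortcuts, form $\cP$. Pruning and excision retire live pieces without altering them. All edges are eventually retired, so $\cP$ partitions $E$.

Let $\cP_i$ consist of the pieces retired after $v_i$ is eliminated. Let $A_i$ be the set of vertices not yet dissolved when $v_i$ is eliminated. An end of a piece is an active vertex or a hub at the time the piece is retired, so the ends of the pieces of $\cP_i$ lie in $A_i$.

\begin{lemma}\label{lem:inv}
Invariant \eqref{inv} holds throughout. At the start of \textsc{Dissolve}$(w)$, cut the routes at the breakpoints of vertices higher than $w$, and call the resulting trails \emph{segments}. Each segment has at most one breakpoint of $w$. Handling that breakpoint changes no other segment and removes no breakpoint of a vertex higher than $w$.
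\end{lemma}

\begin{proof}
Pruning clearly preserves \eqref{inv}. Elimination preserves it because each concatenated route gets one breakpoint of the new hub, which is higher than all other hubs.

The statement about segments follows from \eqref{inv} and the definitions of the two operations. It shows that \eqref{inv} continues to hold for $w$ during \textsc{Dissolve}$(w)$. It remains to consider two consecutive breakpoints of a vertex $z\ne w$ after one operation.

Gluing removes only the breakpoint $\beta$. If $\beta$ had been the only higher breakpoint between the two, then $z$ would have been a candidate.

After an excision at $y$, the stretch between the two breakpoints is unchanged unless it contains the new breakpoint of $y$ in its interior. In that case $z\ne y$, and if $z$ is lower than $y$ we are done. Suppose $z$ is higher than $y$. Apart from $\beta$, no breakpoint of a vertex higher than $y$ was removed. Since $z$ was not a candidate, some breakpoint other than $\beta$, of a vertex higher than $z$, lay between the two. It is still there.
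\end{proof}

\subsection{Paths to Higher Vertices}\label{sec:tracks}

Consider a breakpoint of $y$ on a pruned route or an excised trail that is retired before \textsc{Dissolve}$(y)$ begins. Its \emph{track} follows the retired trail forward, cyclically in the case of an excised trail. It stops at the first breakpoint of a vertex higher than $y$, or at the end of the pruned route.

\begin{lemma}\label{lem:tracks}
Every track of $y$ is a concatenation of pieces that ends at a vertex higher than $y$. Different tracks of $y$ share no piece. Every $y\ne v_n$ has more than $\lambda-\mu$ tracks.
\end{lemma}

\begin{proof}
We show that a track reaches a higher vertex before it reaches another breakpoint of $y$, which gives the first two claims. On a pruned route, this follows from \eqref{inv} and the fact that the route ends at an active vertex.

Now consider a trail excised at $y'$ during \textsc{Dissolve}$(w)$. If $y=y'$, the trail has only one breakpoint of $y$, and the track reaches the breakpoint of $w$. Otherwise $y$ is lower than $y'$. The track then stops at the breakpoint of $y'$ at the latest, and \eqref{inv} applies to the stretch before it.

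The vertex $y$ has $\lambda$ breakpoints on routes when it is eliminated and fewer than $\mu$ when \textsc{Dissolve}$(y)$ begins. In between, each unit decrease of this number leaves one breakpoint of $y$ on a retired trail, and hence gives one track.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}, properties (i) and (ii)]
A route pruned after the elimination of $v_i$ has both ends among $v_{i+1},\dots,v_n$. Each breakpoint on a retired trail ends one piece and starts one. The piece of a shortcut is closed. So $\cW_i$ is balanced at every element other than $\rho$, and therefore at $\rho$ too.

The tracks of $v_i$ consist of pieces of $\cP_i$ and lead from $v_i$ to $\rho$. If $v_i\in Z$ and $\rho\notin Z$, then each track has a piece that starts in $Z$ and ends outside $Z$. These pieces are distinct, so $N(Z)>\lambda-\mu$.
\end{proof}

\subsection{Connectivity of the Hubs}\label{sec:anchors}

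For property (iii) we order the vertices by the time they are dissolved. Say that $u$ \emph{outlasts} $y$ if $u$ is dissolved after $y$, or never.

\begin{definition}
An \emph{anchor} of $y$ is a trail that visits both $y$ and a vertex that outlasts $y$, and that is a concatenation of one or more pieces, all retired during or after the stage in which $y$ becomes light.
\end{definition}

\begin{lemma}\label{lem:anchors}
With probability at least $1-n^{-10}$, every $y\ne v_n$ has at least $\mu/54$ anchors, no two of which share a piece.
\end{lemma}

We first use this lemma to complete the proof of Lemma~\ref{lem:decomp}.

\begin{proof}[Proof of Lemma~\ref{lem:decomp}, property (iii)]
Let $Z$ be a nonempty subset of $U_i\setminus\{\rho\}$, and let $y$ be the vertex of $Z$ that is dissolved last. No hub is light just after $v_i$ is eliminated. So $y$ becomes light later, and its anchors consist of pieces of $\cP_i$.

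A vertex that outlasts $y$ lies in $A_i\setminus Z$, and consecutive pieces of an anchor meet at a vertex of $A_i$. Hence every anchor has a piece that visits both $Z$ and $A_i\setminus Z$. This gives at least $\mu/54=h$ distinct walks of $\cW_i$ that visit both sides of the cut.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:anchors}]
Fix $y$. Call a coin toss an \emph{own toss} if it is made during \textsc{Dissolve}$(y)$. Call it a \emph{joining toss} if it is made after \textsc{Dissolve}$(y)$ and both pieces being glued visit $y$.

The type of a toss is determined before the toss is made. So the tosses of each type form an initial part of a sequence of independent fair coins. By Hoeffding's inequality, the following fails with probability at most $4\sum_{\ell\ge\mu/100}e^{-\ell/18}\le n^{-11}$:
\begin{equation}\label{coins}
\parbox{0.85\linewidth}{For each type and each $\ell\ge\mu/100$, the first $\ell$ tosses of that type, if there are that many, include at least $\ell/3$ heads and at least $\ell/3$ tails.}
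\end{equation}
We assume \eqref{coins} and find the anchors. A union bound over $y$ then proves the lemma.

Let $j<\mu$ be the number of breakpoints of $y$ on routes at the end of the stage in which $y$ becomes light. Light hubs are dissolved lowest first, so only lower vertices are dissolved between this stage and \textsc{Dissolve}$(y)$. This has two consequences. By Lemma~\ref{lem:inv}, $y$ still has $j$ breakpoints when \textsc{Dissolve}$(y)$ begins. Also, every higher vertex that is not dissolved by the end of this stage outlasts $y$.

\paragraph{Case 1: $j<\mu/3$.}
We use the pieces retired in the stage in which $y$ becomes light. If the stage is \textsc{Prune}, it creates at least $\mu-j$ tracks of $y$, and all of them are anchors.

Otherwise the stage is \textsc{Dissolve}$(w)$ for some $w$ higher than $y$. An excision at $y$ leaves a breakpoint of $y$ in its segment, and that segment is not changed again during the stage. So there are at most $j$ excisions at $y$. The remaining excised trails therefore contain at least $\mu-2j>\mu/3$ breakpoints of $y$.

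Consider one of these trails, excised at $y'$ and containing $c\ge1$ breakpoints of $y$. Here $y'$ is higher than $y$ and differs from $w$. If $c=1$, the subtrail from the breakpoint of $y$ to that of $y'$ is an anchor. If $c\ge2$, at most one of the $c$ tracks ends at $w$, since the trail has one breakpoint of $w$. The other tracks are anchors. Either way we get at least $c/2$ anchors, for a total of at least $\mu/6$, and they share no piece.

\paragraph{Case 2: $j\ge\mu/3$.}
We use anchors that are single pieces. At any time from the end of \textsc{Dissolve}$(y)$ onward, let $F$ be the number of retired pieces that are anchors of $y$. Let $L$ be the number of live pieces that visit $y$.

Each of the $j$ breakpoints handled by \textsc{Dissolve}$(y)$ lies in its own segment. If it is excised, the piece starting at it ends at another hub, which outlasts $y$. That piece counts toward $F$. If it is glued and the coin shows tails, the glued piece counts toward $L$.

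Suppose there are $\ell\le j$ own tosses. If $\ell\ge\mu/100$, then \eqref{coins} gives $F+L\ge j-\ell+\ell/3\ge j/3$. If $\ell<\mu/100$, then $F+L\ge j-\ell\ge j/3$. In both cases, $F+L\ge\mu/9$ at the end of \textsc{Dissolve}$(y)$.

Every piece retired afterwards has its ends at vertices that outlast $y$. It is therefore an anchor whenever it visits $y$. The later operations affect $F+L$ as follows.
\begin{itemize}[noitemsep]
\item Pruning, excision and elimination leave $F+L$ unchanged.
\item A gluing in which only one of the two pieces visits $y$ does not decrease $F+L$, since $y$ is then visited by the new live piece or by the closed trail of the shortcut.
\item A joining toss that shows tails decreases $L$ by one.
\item A joining toss that shows heads causes a shortcut whose closed trail visits $y$. It increases $F$ by one and decreases $L$ by at most two.
\end{itemize}
Let $J$ be the number of joining tosses. At the end $L=0$, so $F\ge\mu/9-J$. Also, $F$ is at least the number of joining tosses that show heads. If $J<\mu/18$, the first bound gives $F\ge\mu/18$. Otherwise the second bound and \eqref{coins} give $F\ge J/3\ge\mu/54$.
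\end{proof}

\subsection{Coloring a Balanced Family of Walks}\label{sec:sample}

Many steps of one walk may cross the same cut, so the usual sampling theorem for Eulerian graphs does not apply. We split the walks into two groups. The red walks of each group limit the number of cuts over which we take a union bound for the other group.

The proof uses the following fact, proved in Appendix~\ref{app:trees}.

\begin{lemma}\label{lem:trees}
Let $\cW$ be an $h$-connected family of walks on $U$, where $|U|\le n$ and $h\ge800$. Select each walk independently with probability $1/4$. With probability at least $1-2ne^{-h/60}$, the undirected multigraph formed by the selected steps contains $\lceil h/100\rceil$ edge-disjoint spanning trees of $U$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Independently of the colors, put each walk in group $1$ or group $2$ uniformly at random. For $i\in\{1,2\}$, let $R_i$ be the undirected multigraph formed by the steps of the red walks in group $i$. Call $Z$ \emph{$i$-sparse} if $N(Z)\ge k$ and at most $2N(Z)$ edges of $R_i$ cross $Z$. Call a walk \emph{outgoing} for $Z$ if it starts in $Z$ and ends outside $Z$.

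Condition on the groups and on the colors in group $1$. Suppose that $R_1$ contains $g=\lceil h/100\rceil$ edge-disjoint spanning trees. If $Z$ is $1$-sparse and $N(Z)=s$, then one of these trees has at most $2s/g$ edges crossing $Z$. The tree and these edges determine $Z$ up to complementation. Since $g\le k\le s$ and $h\ge C_0\ln n/\eps^2$, the number of such sets is at most
\[
2g\,n^{2s/g}\le 2s\,e^{\eps^2s/16}.
\]

Fix one such $Z$, and let $s_2\le s$ be the number of its outgoing walks in group $2$. Their colors are still independent and uniform. By Hoeffding's inequality, fewer than $s_2/2-\eps s/4$ of them are red with probability at most $e^{-\eps^2s/8}$. The probability that this happens for some $1$-sparse set is at most
\[
\sum_{s\ge k}2s\,e^{-\eps^2s/16}=O(\eps^{-4})\,e^{-\eps^2k/32}\le n^{-12}.
\]
The last inequality uses $\eps^2k\ge C_0\ln n/\eps$. The same argument applies with the groups exchanged. Together with Lemma~\ref{lem:trees}, this shows that with probability at least $1-n^{-10}$, every set $Z$ that is both $1$-sparse and $2$-sparse has at least $(1-\eps)N(Z)/2$ red outgoing walks.

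Assume this event, and let $N(Z)\ge k$. If at least $k/2$ red steps leave $Z$, we are done, so suppose fewer do. A walk enters $Z$ at most once more than it leaves $Z$, and it enters more often only if it starts outside $Z$ and ends inside. By balance there are exactly $N(Z)$ such walks. Hence fewer than $k/2+N(Z)$ red steps enter $Z$, and at most $2N(Z)$ red steps cross $Z$ in total.

So $Z$ is both $1$-sparse and $2$-sparse. It therefore has at least $(1-\eps)k/2$ red outgoing walks, each of which has a step leaving $Z$.
\end{proof}

\section{Partitions, Skeletons and Packings}\label{sec:apps}

We now derive the theorems of the introduction. The outcome of Theorem~\ref{thm:halve} can be checked by two mincut computations, so we may repeat the algorithm until it succeeds.

\subsection{Unequal Parts and Many Parts}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Delta(x)=C_2x^{2/3}\ln^{1/3}n$. We may assume that $\Delta(1)\ge1$.

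For (a), we show by induction on $\lambda$ that $a+b\le\lambda-6\Delta(\lambda)$ suffices. By symmetry, and since $a=b=0$ is trivial, assume $a\ge b$ and $a\ge1$. Split $G$ into two $\lambda'$-edge-connected halves, where $\lambda'=\lceil\lambda/2-\Delta(\lambda)\rceil$ and $1\le\lambda'\le\lambda/2$. If $a\le\lambda'$, we are done. Otherwise, use $\Delta(\lambda')\le\frac23\Delta(\lambda)$ and $\lambda-2\lambda'\le2\Delta(\lambda)$ to get
\[
(a-\lambda')+b\le\lambda-\lambda'-6\Delta(\lambda)\le\lambda'-4\Delta(\lambda)\le\lambda'-6\Delta(\lambda').
\]
By induction, the second half splits into an $(a-\lambda')$-edge-connected part and a $b$-edge-connected part. Add the first half to the former.

For (b), let $x=\lambda/t$. We may assume $x\ge1$, since otherwise the claimed bound is negative. We split recursively. Suppose a subgraph must be divided into $s\ge2$ parts and has mincut at least $sy$, where $0<y\le x$. Apply (a) with connectivity $\lceil sy\rceil\le2sx$. This gives two subgraphs with mincuts at least $\lfloor s/2\rfloor y'$ and $\lceil s/2\rceil y'$, where
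\[
y'=y-\frac{6\Delta(2sx)+2}{s}=y-O\bigl(\Delta(x)\,s^{-1/3}\bigr).
\]
If $y'\le0$, any further division will do. Along each branch of the recursion, $s$ shrinks by a factor of at least $3/2$ per level. So the terms $s^{-1/3}$ sum to $O(1)$, and every final part has mincut at least $x-O(\Delta(x))$.
\end{proof}

\subsection{Skeletons and Packings}

We use Edmonds' theorem~\cite{Edm73} in the following form. A $k$-edge-connected digraph has $k$ edge-disjoint out-arborescences with any prescribed roots, and likewise $k$ edge-disjoint in-arborescences. (To prescribe the roots, add a new vertex with one edge to each of them and apply the single-root version.)

\begin{proof}[Proof of Theorem~\ref{thm:skeleton}]
For $C$ large enough, Theorem~\ref{thm:main}(b) gives $t$ parts that are $k$-edge-connected, where $k=\lceil(1-\eps)\lambda/t\rceil$. Choose one part uniformly at random. Inside it, take $k$ disjoint out-arborescences and $k$ disjoint in-arborescences, all with the same root, and let $H$ be their union. Then $H$ is $k$-edge-connected and has at most $2kn$ edges, which gives (i) and (ii).

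Let $X$ be the value in $H$ of a fixed minimum cut of $G$. The variable $X-(1-\eps)\lambda/t$ is nonnegative and has expectation at most $\eps\lambda/t$. Markov's inequality gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
Suppose $a$ in-arborescences and $b$ out-arborescences are requested, with $a+b$ as in Theorem~\ref{thm:main}(a). Split $G$ accordingly and apply Edmonds' theorem to each part. For the second statement, take $a=b$ and one common root. The union of an in-arborescence and an out-arborescence with the same root is strongly connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dijoin}]
We use the reduction of Shepherd and Vetta~\cite{SV05}. Form $G$ by replacing each edge $e=(u,v)$ with $\tau$ copies of $(u,v)$ and $w(e)$ copies of $(v,u)$. Let $Y$ be a nonempty proper vertex set. If an original edge leaves $Y$, then its $\tau$ copies leave $Y$ in $G$. Otherwise the original edges entering $Y$ form a dicut, and at least $\tau$ reversed copies leave $Y$. So $G$ is $\tau$-edge-connected.

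A strongly connected spanning subgraph of $G$ contains a reversed copy of some edge of every dicut. Hence the subgraphs given by Theorem~\ref{thm:packing} yield the required dijoins.
\end{proof}

\begin{thebibliography}{CCPS21}\small

\bibitem[BBHY22]{BBHY22} J.~Bang-Jensen, S.~Bessy, F.~Havet, and A.~Yeo. Arc-disjoint in- and out-branchings in digraphs of independence number at most 2. \emph{J. Graph Theory} 100 (2022), 294--314.

\bibitem[BY04]{BY04} J.~Bang-Jensen and A.~Yeo. Decomposing $k$-arc-strong tournaments into strong spanning subdigraphs. \emph{Combinatorica} 24 (2004).

\bibitem[CCPS21]{CCPS21} R.~Cen, Y.~Cheng, D.~Panigrahi, and K.~Sun. Sparsification of directed graphs via cut balance. In \emph{ICALP}, 2021.

\bibitem[CLN+21]{CLN+21} R.~Cen, J.~Li, D.~Nanongkai, D.~Panigrahi, K.~Quanrud, and T.~Saranurak. Minimum cuts in directed graphs via partial sparsification. In \emph{FOCS}, 2021. arXiv:2111.08959.

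\bibitem[CLR23]{CLR23} G.~Cornu\'ejols, S.~Liu, and R.~Ravi. Approximately packing dijoins via nowhere-zero flows. arXiv:2311.04337.

\bibitem[Edm73]{Edm73} J.~Edmonds. Edge-disjoint branchings. In \emph{Combinatorial Algorithms}, 91--96. Algorithmics Press, 1973.

\bibitem[FLSW26]{FLSW26} H.~Fleischmann, J.~Li, T.~Saranurak, and B.~Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898.

\bibitem[Fra11]{Fra11} A.~Frank. \emph{Connections in Combinatorial Optimization}. Oxford University Press, 2011.

\bibitem[IT18]{IT18} M.~Ikeda and S.~Tanigawa. Cut sparsifiers for balanced digraphs. In \emph{WAOA}, 2018.

\bibitem[Kar98]{Kar98} D.~R.~Karger. Random sampling and greedy sparsification for matroid optimization problems. \emph{Math. Program.} 82 (1998).

\bibitem[Kar99]{Kar99} D.~R.~Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.} 24 (1999).

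\bibitem[Kar00]{Kar00} D.~R.~Karger. Minimum cuts in near-linear time. \emph{J. ACM} 47 (2000), 46--76.

\bibitem[Mad74]{Mad74} W.~Mader. Ecken vom Innen- und Au{\ss}engrad $n$ in minimal $n$-fach kantenzusammenh\"angenden Digraphen. \emph{Arch. Math.} 25 (1974).

\bibitem[Mad82]{Mad82} W.~Mader. Konstruktion aller $n$-fach kantenzusammenh\"angenden Digraphen. \emph{European J. Combin.} 3 (1982).

\bibitem[Mos25]{Mos25} R.~Mosenzon. Almost-optimal approximation algorithms for global minimum cut in directed graphs. arXiv:2512.09080.

\bibitem[NW61]{NW61} C.~St.~J.~A.~Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.} 36 (1961).

\bibitem[Qua25]{Qua25} K.~Quanrud. Approximating directed connectivity in almost-linear time. arXiv:2512.00176.

\bibitem[SV05]{SV05} F.~B.~Shepherd and A.~Vetta. Visualizing, finding and packing dijoins. In \emph{Graph Theory and Combinatorial Optimization}. Springer, 2005.

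\bibitem[Tho89]{Tho89} C.~Thomassen. Configurations in graphs of large minimum degree, connectivity, or chromatic number. \emph{Ann. New York Acad. Sci.} 555 (1989).

\bibitem[Tut61]{Tut61} W.~T.~Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{J. London Math. Soc.} 36 (1961).

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:trees}}\label{app:trees}

We begin with a standard component-merging argument; compare~\cite{Kar98}. Start with no walks, and in each round add every walk independently with probability $1/h$. Suppose the steps added so far form $c\ge2$ components on $U$. At least $h$ walks visit both a given component and its complement. So in the next round, that component is joined to another with probability at least $1-1/e>1/2$. The number of components drops by at least half the number that are joined, so its expectation after the round is at most $3c/4$.

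After $\lfloor h/8\rfloor$ rounds, each walk has been added with probability at most $1/8$, independently of the others. Hence a sample of the walks at rate $1/8$ is disconnected with probability at most $n(3/4)^{\lfloor h/8\rfloor}$.

Now let $q=\lfloor h/40\rfloor$, and let $\delta$ be the probability that the sample at rate $1/4$ has a cut with fewer than $q$ edges. The edges of such a cut belong to fewer than $q$ walks. Deleting each sampled walk with probability $1/2$ gives a sample at rate $1/8$, and it deletes all those walks with probability at least $2^{-q}$. Therefore
\[
\delta\le 2^q\,n\,(3/4)^{\lfloor h/8\rfloor}\le 2ne^{-h/60}.
\]
Finally, a $q$-edge-connected undirected multigraph has $\lfloor q/2\rfloor$ edge-disjoint spanning trees~\cite{NW61,Tut61}, and $\lfloor q/2\rfloor\ge\lceil h/100\rceil$ for $h\ge800$. \qed

\end{document}
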